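\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\soc}{\operatorname{soc}}
\newcommand{\Std}{\operatorname{Std}}
\newcommand{\Bi}{\mathbf{i}}
\newcommand{\Bj}{\mathbf{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\eu}{\mathrm{e}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\Large\bf Hook lengths and modular representations}
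\bigskip

{\small
\begin{quote}
\noindent{\em Abstract.}
We prove an approximate hook length formula for every simple module over an
affine or cyclotomic Hecke algebra of type A, over any field. The hook lengths
are read off from the crystal. They determine the $n$th root of the dimension up
to a factor logarithmic in that root, with constants independent of the rank $n$,
the parameters and the characteristic.

For symmetric groups, we deduce that every simple module $D$ is a composition
factor of a Specht module of dimension at most $(\dim D)^C$, where $C$ is
absolute. In a fixed characteristic $p$ we remove the logarithm: the dimensions of
$D^\la$ and $S^\la$ differ by a factor of at most $C_p^n$.
\end{quote}}
\bigskip

\section{Introduction}

The hook length formula tells us at a glance how large an irreducible
representation of $S_n$ over $\C$ is. For a Hecke algebra at a root of unity, the
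corresponding dimensions are alternating sums governed by a canonical basis. This
is Ariki's theorem \cite{Ar}, which Webster \cite{We} extended to cyclotomic
Cherednik algebras by means of diagrammatic algebras. These algebras make sense
over any field, but in characteristic $p$ the canonical basis no longer describes
their simple modules. Williamson \cite{Wi} showed that it fails even in the range
predicted by James's conjecture; see \cite{Sp} for a small example.

The crystal, on the other hand, is the same over all fields. In this paper we show
that it already controls the size of every simple module.

Let $L$ be a finite dimensional simple module over an affine Hecke algebra $H_n$
of type A, degenerate or not. This includes the simple modules over symmetric
groups and over cyclotomic Hecke algebras of every level. We take $L$ apart in
rounds, applying each Kashiwara operator as often as possible in each round. The
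{\bf hook length} of one of the $n$ boxes of $L$ is the number of the round in
which it is removed (Definition \ref{def:hook}). Call a module {\bf monomial} if it
is induced from a one-dimensional module over a parabolic subalgebra.

\begin{itheorem}\label{thmA}
Let $h_1,\dots,h_n$ be the hook lengths of $L$, and let
$g=n/(h_1\cdots h_n)^{1/n}$. Then
\[
\frac{g}{23\,(2+\log_2 g)}\ \le\ (\dim L)^{1/n}\ \le\ 2^{14}g .
\]
In fact, $L$ is a composition factor of a monomial module of dimension at most
$(2^{14}g)^n$. If the hook lengths meet only $J$ of the intervals $[2^j,2^{j+1})$,
then $2+\log_2g$ can be replaced by $J$.
\end{itheorem}

Since $g^n$ is within a factor $\eu^n$ of $n!/h_1\cdots h_n$, this is an approximate
hook length formula. Note that $g$ does not depend on the field. So the dimensions
predicted by James's conjecture, although sometimes wrong, are correct to the
accuracy of Theorem \ref{thmA}, even outside the conjectured range.

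For symmetric groups we can also handle modules of small dimension. Write
$D^\la\otimes\operatorname{sgn}\cong D^{\la^M}$, and let $B(D)$ be the least
dimension of a Specht module having $D$ as a composition factor.

\begin{itheorem}\label{thmB}
There is an absolute constant $C$ with the following property. Let $D=D^\la$ be a
simple $S_n$-module over any field, with $m=n-\max(\la_1,\la^M_1)>0$, and put
$d=(\dim D)^{1/m}$. Then $d\ge 2^{1/3}$, and
\[
\dim D\ \le\ B(D)\ \le\ (C\log 2d)^{10m}\dim D .
\]
In particular, $B(D)$ is bounded by an absolute power of $\dim D$, and
$\log\dim D\sim\log B(D)$ as $d\to\infty$.
\end{itheorem}

The Specht module here cannot always be $S^\la$. For example, $D^{(a^{p-1})}$ is the
sign representation, while $\dim S^{(a^{p-1})}=(p-1)^{n-o(n)}$ as $a\to\infty$. Our
last theorem says that in fixed characteristic the discrepancy is never worse than
exponential.

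\begin{itheorem}\label{thmC}
For each prime $p$ there is a constant $C_p$ such that, for every $p$-regular
partition $\la$ of every $n$,
\[
C_p^{-n}\,\frac{n!}{\la_1!\la_2!\cdots}\ \le\ \dim D^\la\ \le\ \dim S^\la\ \le\
\frac{n!}{\la_1!\la_2!\cdots}.
\]
\end{itheorem}

Earlier general bounds concern mostly the small end of the spectrum. James
\cite{J2} determined the growth of $\dim D^\la$ when $n-\la_1$ is fixed, and M\"uller
\cite{Mu} classified the simple modules of dimension at most $n^3$. Kleshchev,
M\"uller and Tiep \cite{KMT} proved lower bounds which are asymptotically sharp when
$n-\la_1$ is small, and bounds exponential in $m$ in general. Lemma \ref{lem:exp} and
Proposition \ref{prop:row} below are variants of their results, suited to our purpose.

Bounding a dimension from below by factorials along a path in the crystal is an old
idea; it underlies the ladder monomials of \cite{LLT}. For fixed $p$, ladders give
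Theorem \ref{thmC} with a loss of $(C_p\log n)^n$. The new point in Theorem \ref{thmA}
is the matching {\em upper} bound, uniform in all parameters. We prove it by studying
generic pairs of commuting nilpotent matrices, using the geometric crystal of Lusztig,
Kashiwara and Saito \cite{Lu,KS}. Theorem \ref{thmC} needs paths outside the crystal,
which come from Kleshchev's branching multiplicities \cite{K1}.

These results are estimates. They do not compute modular characters, and we have not
been able to remove the logarithm from Theorem \ref{thmA} in general.

\section{Crystals and hook lengths}

\subsection{Hecke algebras}\label{sec:hecke}

Fix an algebraically closed field $\Bbbk$. Let $H_n$ be the affine Hecke algebra of
$GL_n$ with parameter $q\ne0,1$, or the degenerate affine Hecke algebra. All modules
are finite dimensional. We take the eigenvalues of the polynomial generators to lie in
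a set $U$ which is a finite union of orbits of $u\mapsto qu$ (respectively
$u\mapsto u+1$). We regard $U$ as a quiver with these arrows, so its components are
lines or oriented cycles with at least two vertices. We write $\circ$ for induction,
and $E_i$ for $i$-restriction, $i\in U$.

We use the following standard facts.
\begin{enumerate}
\item[(H1)] The simple modules $L(b)$ are indexed by the crystal $B(\infty)$ of $U$.
If $\ep=\ep_i(b)$, then $E_i^\ep L(b)$ has $\ep!$ composition factors, all isomorphic to
$L(\tilde e_i^\ep b)$. The functors $E_i$ and $E_j$ commute if $i$ and $j$ are not
adjacent. See \cite{K2,LV}.
\item[(H2)] These module categories are described by the KLR algebra of $U$, which is
defined over $\Z$ \cite{BK1}. We can therefore reduce modules from a complex Hecke
algebra with the same quiver to $\Bbbk$. The reduction of $L_\C(b)$ has $L_\Bbbk(b)$ as a
composition factor \cite[Thm.~5.17]{BK2}.
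\end{enumerate}

\subsection{Hook lengths}

Choose a partition $U=U_0\sqcup U_1\sqcup U_2$ such that no part contains two adjacent
vertices. Any choice will do. Write $\tilde e_i^{\max}b=\tilde e_i^{\ep_i(b)}b$.

\begin{definition}\label{def:hook}
A {\bf round} consists of applying $\tilde e_i^{\max}$ for all $i\in U_0$, then for all
$i\in U_1$, then for all $i\in U_2$. Starting from $b$, let $k_t$ be the number of boxes
removed in the $t$th round. The {\bf hook lengths} of $b$ are the multiset in which $t$
occurs $k_t$ times.
\end{definition}

Each round removes at least one box until none is left. Hence the hook lengths are at
most $n$, and $g\ge1$.

\begin{example}
For $S^\la$ in characteristic $0$, let $U_0$ and $U_1$ be the even and odd integers. A
round removes all corners of even content, and then all corners of odd content. The hook
length of a box lies between one quarter of its classical hook length and the classical
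hook length. For $D^\la$ in characteristic $p$, one removes normal nodes instead of corners.
\end{example}

\subsection{The lower bound}

\begin{lemma}\label{lem:lower}
We have $\dim L(b)\ge3^{-n}\prod_tk_t!$.
\end{lemma}
\begin{proof}
Suppose that the operators for one part $U_a$ remove $\ep_i$ boxes of residue $i$, and
$k$ boxes in all, taking $b$ to $b'$. By (H1), the module $\prod_iE_i^{\ep_i}L(b)$ has
dimension $\prod_i\ep_i!\cdot\dim L(b')$. The $k!/\prod_i\ep_i!$ reorderings of this
product give different summands of the restriction of $L(b)$, all of the same dimension.
Thus $\dim L(b)\ge k!\dim L(b')$. Now use $k'!\,k''!\,k'''!\ge3^{-k}k!$ when
$k=k'+k''+k'''$.
\end{proof}

\begin{proposition}\label{prop:lower}
The lower bounds of Theorem \ref{thmA} hold.
\end{proposition}
\begin{proof}
Let $n_j$ be the number of hook lengths in $[2^j,2^{j+1})$. This interval contains $2^j$
integers, so the product of $k_t!$ over it is at least $n_j!/2^{jn_j}$. Therefore
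\[
\dim L\ \ge\ 3^{-n}\,\frac{\prod_jn_j!}{h_1\cdots h_n}\ \ge\
\Big(\frac{g}{3\eu}\Big)^n\binom{n}{n_0,n_1,\dots}^{-1}.
\]
If only $J$ of the $n_j$ are nonzero, the multinomial coefficient is at most $J^n$.

In general, put $u_j=\lfloor\log_2n\rfloor-j$ and $u=\frac1n\sum_jn_ju_j$. Then
$0\le u\le1+\log_2g$. Let $z=u/(1+u)$. The numbers $(1-z)z^{u_j}$, for $u_j\ge 0$, sum
to at most $1$. The multinomial theorem then gives
\[
\binom{n}{n_0,n_1,\dots}\le(1-z)^{-n}z^{-nu}\le\big(\eu(1+u)\big)^n .
\]
Since $3\eu^2<23$, the result follows.
\end{proof}

\section{Comparison with monomial modules}

\subsection{Commuting operators}

We first recall the geometric model of the crystal. Consider $U$-graded complex vector
spaces $M$ with commuting nilpotent operators $x$ and $y$, where $x$ moves degrees along
the arrows and $y$ moves them against the arrows. We view $M$ as a $\C[x,y]$-module. The
graded Jordan type of $x$ is a {\bf multisegment} $\fm$, and we write $O_\fm$ for the
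corresponding orbit. A multisegment is {\bf aperiodic} if, for every length and every
cycle of $U$, some vertex of that cycle starts no block of that length. This condition
passes to sub-multisegments.

Each block determines a one-dimensional module whose eigenvalues follow the arrows.
Inducing these gives a monomial module $\Std(\fm)$, well defined in the Grothendieck
group. We use the following results, where Hecke algebras are taken over $\C$.

\begin{enumerate}
\item[(G1)] The irreducible components $Z_b$ of the varieties of pairs $(x,y)$ are
indexed by $b\in B(\infty)$. If $M$ is generic in $Z_b$, then the degree $i$ part
$\soc_iM$ of its socle has dimension $\ep_i(b)$, and $M/\soc_iM$ is generic in the
component indexed by $\tilde e_i^{\max}b$ \cite{KS}.
\item[(G2)] There is a bijection $b\mapsto\fm(b)$ onto the aperiodic multisegments such
that $Z_b$ is the closure of the set of all commuting pairs with $x\in O_{\fm(b)}$
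\cite[\S15]{Lu}.
\item[(G3)] The module $L(b)$ is a composition factor of $\Std(\fm(b))$. If it is a
composition factor of $\Std(\fn)$, then $O_\fn\subset\overline{O_{\fm(b)}}$ \cite{Ar}.
The labellings in (H1), (G1) and (G3) agree \cite{LTV,Sa}.
\end{enumerate}

The sign automorphism of $H_n$ reverses the arrows of the quiver and respects induction
and the Kashiwara operators. By (G1), it acts on components by exchanging $x$ and $y$. So
(G2) and (G3) also hold for the Jordan type of $y$, with one-dimensional modules whose
eigenvalues go against the arrows.

\begin{lemma}\label{lem:split}
If $\fm(b)=\fm''+\fm(b')$, then $L(b)$ is a composition factor of $\Std(\fm'')\circ L(b')$.
The same holds for $y$ in place of $x$.
\end{lemma}
\begin{proof}
We know that $L(b)$ occurs in $\Std(\fm'')\circ L(b_1)$ for some composition factor
$L(b_1)$ of $\Std(\fm(b'))$. Hence it occurs in $\Std(\fm''+\fm(b_1))$. If $b_1\ne b'$,
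then $O_{\fm(b_1)}$ is strictly above $O_{\fm(b')}$ in the closure order. But then
$O_{\fm''+\fm(b_1)}$ is strictly above $O_{\fm(b)}$, contradicting (G3).
\end{proof}

\subsection{Removing long blocks}

We next introduce a statistic which treats $x$ and $y$ symmetrically. For $M$ generic in
$Z_b$, let
\[
\delta_T(b)=\operatorname{codim}_M(\ker x^T\cap\ker y^T),\qquad
\Phi(b)=\sum_{j\ge0}\delta_{2^j}(b).
\]
At a special point of $Z_b$, the codimension can only be smaller.

\begin{lemma}\label{lem:hookPhi}
We have $\sum_i\log_2h_i\le n+\Phi(b)$.
\end{lemma}
\begin{proof}
By (G1), a round replaces a generic module by a generic quotient, and the kernel contains
the whole socle. After $2T-1$ rounds we have thus removed every element killed by
$(x,y)^{2T-1}$, and in particular all of $\ker x^T\cap\ker y^T$. So at most $\delta_T(b)$
hook lengths exceed $2T$. Now sum the inequality $\log_2h\le\#\{j\ge0\mid h>2^j\}$ over
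all boxes.
\end{proof}

Let $X(s)$ be the total length of the Jordan blocks of $x$ of length at least $s$, at a
generic point of $Z_b$. Define $Y(s)$ in the same way for $y$. Among all the numbers
$s^{1/2}X(s)$ and $s^{1/2}Y(s)$, for positive integers $s$, choose a largest one. By
symmetry, we may assume that it is $s^{1/2}X(s)$. Put $w=X(s)$, so that
\begin{equation}\label{eq:max}
X(u),\,Y(u)\ \le\ w\,(s/u)^{1/2}\qquad\text{for all }u\ge1 .
\end{equation}
Let $b'$ be obtained by deleting the blocks of length at least $s$ from $\fm(b)$.

\begin{proposition}\label{prop:step}
We have $\Phi(b)\le\Phi(b')+w\log_2s+13w$.
\end{proposition}
\begin{proof}
Let $M$ be generic in $Z_b$, and let $T$ be a power of $2$.

{\bf Large $T$:} Suppose $2T>s$. Then $\delta_T(b)$ is at most the sum of the ranks of
$x^T$ and $y^T$. By \eqref{eq:max}, it is at most $2w(s/T)^{1/2}$. These terms sum to at
most $2\sqrt2\,w/(1-2^{-1/2})<10w$.

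{\bf Small $T$:} Suppose $2T\le s$. Write $M=M'\oplus M''$ as a graded $\C[x]$-module,
where $M''$ is the sum of the blocks of length at least $s$. Let $y'$ be the component of
$y$ mapping $M'$ to $M'$. It commutes with $x$, so $(x,y')$ is a point of $Z_{b'}$ by (G2).
Put
\[
N=\ker x^T\subset M,\qquad P=N\cap x^{s-T}M,
\]
and define $N'$ and $P'$ in the same way for $M'$. The spaces $N,P$ are stable under $y$,
and $N',P'$ are stable under $y'$.

The key point is that $P$ contains $N\cap M''$. Therefore $N/P\cong N'/P'$, with $y$
acting as $y'$. The kernel and cokernel of an endomorphism have the same dimension, so
\[
\dim\ker(y^T|_N)=\dim N/y^TN\ \ge\ \dim N'/(P'+y'^TN')\ \ge\ \dim\ker(y'^T|_{N'})-\dim P' .
\]
Since $\dim M''=w$, this gives $\delta_T(b)\le\delta_T(b')+w+\dim P'$.

Only blocks of length greater than $s-T\ge s/2$ meet $P'$, and each contributes at most
$T$ to its dimension. By \eqref{eq:max}, there are at most $2\sqrt2\,w/s$ such blocks.
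There are $\lfloor\log_2s\rfloor$ small values of $T$, and their sum is less than $s$. So
the terms $w+\dim P'$ contribute at most $w\log_2s+3w$ in total.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By Proposition \ref{prop:lower}, only the statement about monomial modules remains. By (H2),
we may work over $\C$. Apply Lemma \ref{lem:split} and Proposition \ref{prop:step}
repeatedly, choosing between $x$ and $y$ afresh each time. We find that $L(b)$ is a
composition factor of a module induced from one-dimensional modules of ranks
$c_1,c_2,\dots$, where
\[
\Phi(b)\le\sum_ic_i\log_2c_i+13n .
\]
By Lemma \ref{lem:hookPhi}, we have $h_1\cdots h_n\le2^{14n}\prod_ic_i^{c_i}$. The
dimension of the induced module is thus
\[
\frac{n!}{\prod_ic_i!}\ \le\ \frac{n^n}{\prod_ic_i^{c_i}}\ \le\ (2^{14}g)^n.\qedhere
\]
\end{proof}

\subsection{The longest block}

Let $\ell(b)$ be the length of the longest Jordan block of either $x$ or $y$ at a generic
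point of $Z_b$, and let $m(b)=n-\ell(b)$. We return to an arbitrary field $\Bbbk$.

\begin{corollary}\label{cor:long}
We have $\dim L(b)\ge n!/(6\ell(b))^n$.
\end{corollary}
\begin{proof}
Since $\delta_{\ell(b)}(b)=0$, there are at most $2\ell(b)$ rounds. Hence
$\prod_tk_t!\ge n!/(2\ell(b))^n$, and Lemma \ref{lem:lower} applies.
\end{proof}

\begin{lemma}\label{lem:exp}
We have $\dim L(b)\ge2^{m(b)/3}$.
\end{lemma}
\begin{proof}
We induct on $n$, proving also that $\dim L(b)\ge2^{(m(b)+1)/3}$ when
$\sum_i\ep_i(b)\ge2$. Passing to a quotient does not lengthen Jordan blocks, so
$m(\tilde e_i^{\max}b)\ge m(b)-\ep_i(b)$. By (H1) and induction,
\[
\dim L(b)\ \ge\sum_{\ep_i(b)>0}\ep_i(b)!\;2^{(m(b)-\ep_i(b))/3}.
\]
This proves the stronger bound when $\sum_i\ep_i(b)\ge2$.

Now suppose that a generic $M$ has simple socle. If $M/\soc M$ has socle of dimension at
least $2$, apply the stronger bound to this quotient. Otherwise, the dual of $M$ is a local
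quotient of $\C[x,y]$ of embedding dimension at most $1$. It is then generated by $x$ or by
$y$, so $m(b)=0$.
\end{proof}

\section{Symmetric groups in arbitrary characteristic}

Let $p$ be the characteristic of $\Bbbk$, possibly $0$. We regard $S_n$-modules as modules
over the degenerate affine Hecke algebra by means of the Jucys--Murphy elements. A monomial
module restricts to a module induced from a linear character of a Young subgroup. This
lifts to characteristic $0$, so its dimension bounds $B(D)$ for each composition factor $D$.
Theorem \ref{thmA} therefore gives an absolute constant $C_1$ such that
\begin{equation}\label{eq:B}
B(D)\le\big(C_1\log(2d_n)\big)^n\dim D,\qquad d_n=(\dim D)^{1/n}.
\end{equation}

Suppose $D^\la=L(b)$. If $D^\la$ occurs in the permutation module $M^\mu$, then $\la$
dominates $\mu$. Applying (G3) and (H2) to both $x$ and $y$, we get
\begin{equation}\label{eq:ell}
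\ell(b)\le\max(\la_1,\la_1^M).
\end{equation}
For instance, if $\la_1,\la_1^M\le K\sqrt n$, then Corollary \ref{cor:long} gives
$\dim D^\la\ge\sqrt{n!}/(10K)^n$. All decomposition numbers $d_{\mu\la}=[S^\mu:D^\la]$ in
such a column are thus at most $(10K)^n$, in every characteristic.

\subsection{A long first row}

We use James's row removal theorem \cite{J1}: if $\mu$ and $\la$ have the same first row,
then deleting it does not change $d_{\mu\la}$.

\begin{proposition}\label{prop:row}
Let $\nu$ be a $p$-regular partition of $m$, and let $c>m$. Then
\[
\dim D^{(c,\nu)}\ \ge\ \binom{\lfloor(c-1)/2\rfloor}{m}\dim D^\nu .
\]
\end{proposition}
\begin{proof}
For a word $\Bi$ in the residues, let $e(\Bi)$ be the corresponding idempotent, and let
$f^\mu_\Bi$ be the number of standard tableaux of shape $\mu$ with residue sequence $\Bi$.
Then
\begin{equation}\label{eq:char}
f^\mu_\Bi=\sum_\la d_{\mu\la}\dim e(\Bi)D^\la .
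\end{equation}
Fix a word $\Bj=j_1\cdots j_m$ and integers $1\le a_1<\dots<a_m\le(c-1)/2$. Let $r_u$ be
the smaller element of $\{2a_u,2a_u+1\}$ with $r_u\not\equiv j_u-1\pmod p$. Form $\Bi$ from
the word $0,1,\dots,c-1$ by inserting $j_u-1$ after its $r_u$th letter, for each $u$.
Reading $\Bi$ from the left, we can recognize the inserted letters. So different choices of
$\Bj$ and $(a_u)$ give different words.

Cut $\Bi$ into $c$ pieces, each consisting of an original letter and the inserted letter
following it, if there is one. The residues in a piece are never of the form $i,i+1$. So, in
a tableau with residue sequence $\Bi$, each piece adds at most one box to the first row.
Hence $f^\mu_\Bi=0$ if $\mu_1>c$.

If $\mu=(c,\bar\mu)$, each piece must add exactly one box to the first row. There is a
choice only when its two letters are equal. The first row never obstructs the other boxes,
because $r_u-1\ge u$. Thus $f^\mu_\Bi=2^af^{\bar\mu}_\Bj$, where $a$ is the number of pieces
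with two equal letters.

By \eqref{eq:char} and unitriangularity, $e(\Bi)D^\la=0$ if $\la_1>c$. Row removal and the
linear independence of the columns of the decomposition matrix then give
$\dim e(\Bi)D^{(c,\nu)}=2^a\dim e(\Bj)D^\nu$. Now sum over $\Bj$ and $(a_u)$.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

Lemma \ref{lem:exp} and \eqref{eq:ell} give $d\ge2^{1/3}$. If $m\ge n/10$, the required
bound follows from \eqref{eq:B}, since $d_n\le d$.

Suppose that $m<n/10$. Tensoring with the sign representation preserves $B(D)$, so we may
assume that $\la=(c,\nu)$ with $c=n-m$. By row removal,
$B(D^\la)\le\binom nmB(D^\nu)$. Since $\lfloor(c-1)/2\rfloor-m+1>n/3$, Proposition
\ref{prop:row} gives
\[
\binom nm\dim D^\nu\le3^m\dim D^\la .
\]
Applying \eqref{eq:B} to $D^\nu$, we obtain $B(D^\la)\le(3C_1\log2d)^m\dim D^\la$.

The last assertions of the theorem follow because $\log(C\log2d)/\log d$ is bounded for
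$d\ge2^{1/3}$ and tends to $0$ as $d\to\infty$. \qed

\section{Symmetric groups in fixed characteristic}

The logarithm in Theorem \ref{thmA} arises because a path in the crystal deals with rows of
very different lengths one scale at a time. We now construct paths which deal with all
scales simultaneously. Only the first inequality of Theorem \ref{thmC} needs proof.

Recall that a removable node $A$ of residue $i$ is {\bf normal} if the addable $i$-nodes
above $A$ can be matched with distinct removable $i$-nodes, each lying strictly between $A$
and its partner. The {\bf height} of $A$ is the number of normal $i$-nodes weakly above it.
Kleshchev \cite{K1} proved that if $A$ is normal and $\la\setminus A$ is $p$-regular, then
the multiplicity of $D^{\la\setminus A}$ in the restriction of $D^\la$ is the height of $A$.
Consequently, $\dim D^\la$ is at least the sum, over all ways of emptying $\la$ by such
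steps, of the product of the heights.

Throughout this section, we fix
\[
\kappa=p-1,\qquad E=p\kappa,\qquad \rho=4p .
\]

\subsection{Profiles and sweeps}

Define the {\bf level} of the node in row $r$ and column $j$ to be $r+\kappa j$. Its residue
is minus its level, modulo $p$. A {\bf profile} is a sequence of integers
$t_1\ge\dots\ge t_N\ge t_{N+1}=0$. It determines the partition whose $r$th row consists of
the nodes of level at most $t_r$, for $r\le N$. This row has length
$\max(0,\lfloor(t_r-r)/\kappa\rfloor)$, so the partition is $p$-regular.

Conversely, let $\la$ be $p$-regular with $N$ rows. Then $\la_{r+\kappa}<\la_r$ for
$r\le N$. It follows that $\la$ comes from the profile
$t_r=\max_{r\le s\le N}(s+\kappa\la_s)$, and that
\begin{equation}\label{eq:size}
t_r<r+\kappa(\la_r+1),\qquad N^2\le2\kappa n .
\end{equation}

A {\bf move} in row $r$ lowers $t_r$ by $1$. It is allowed when $t_r>t_{r+1}$, and it removes
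either one node or none. We call it {\bf synchronized} if, just before it, $t_s\equiv t_r\pmod E$
for all $s$ with $r/\rho<s\le r$.

\begin{lemma}\label{lem:height}
A node removed by a synchronized move in row $r$ is normal, of height at least $r/2p$.
\end{lemma}
\begin{proof}
The node has level $t_r$, so $t_r\equiv r\pmod\kappa$. Let $i$ be its residue, and let
$a=\lfloor r/\rho\rfloor$. Consider a row $s$ with $a<s\le r$.

The first node beyond this row has level in $(t_s,t_s+\kappa]$, so its residue is not $i$.
If $s\equiv r\pmod\kappa$, then the last node of the row has level $t_s$. It has residue $i$,
and it is removable because $t_{s+1}\le t_s$.

These rows therefore contain at least $(r-a)/\kappa$ removable $i$-nodes and no addable ones.
The rows above them contain at most $a$ addable $i$-nodes. Since $(r-a)/\kappa-a\ge r/2p$,
the lemma follows.
\end{proof}

A {\bf sweep} over $(a,k]$ is the sequence of moves in rows $k,k-1,\dots,a+1$. A
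{\bf timetable} is a finite collection of sweeps, each with a time interval in $[0,3]$, such that:
\begin{itemize}
\item sweeps with a row in common have disjoint intervals;
\item however the moves of each sweep are spread, in order, over its interval, every move is
allowed and synchronized;
\item the final profile is $0$.
\end{itemize}
For a node $A$ of $\la$, let $r(A)$ be its row, and let $\tau(A)$ be the duration of the sweep
which removes it.

\begin{lemma}\label{lem:volume}
For any timetable starting from $\la$,
\[
\dim D^\la\ \ge\ \frac{\exp(-\Sigma)}{(6p\eu)^n}\cdot\frac{n!}{\prod_r\la_r!},
\qquad\text{where }\ \Sigma=\sum_{A\in\la}\frac1{\tau(A)\,\la_{r(A)}} .
\]
\end{lemma}
\begin{proof}
Consider the region of $[0,3]^n$ formed by the possible removal times of the nodes. A sweep
of duration $\tau$ which removes $v$ nodes contributes a factor $\tau^v/v!$ to its volume.
These nodes lie in distinct rows, so by Lemma \ref{lem:height} their heights have product at
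least $v!/(2p)^v$.

A generic point of the region determines an order of removal, and each order accounts for
volume at most $3^n/n!$. By Kleshchev's theorem,
\[
\dim D^\la\ge\frac{n!}{(6p)^n}\prod_A\tau(A).
\]
Finally, use $\log(1/\tau)\le\log\la_r+1/(\tau\la_r)$ and $\la_r^{\la_r}\le\eu^{\la_r}\la_r!$.
\end{proof}

\subsection{Constructing a timetable}

Theorem \ref{thmC} follows from Lemma \ref{lem:volume} and the next result.

\begin{proposition}
Every $p$-regular partition of $n$ has a timetable with $\Sigma=O_p(n)$.
\end{proposition}
\begin{proof}
We use three phases, each of duration $1$.

{\bf Synchronize:} For $k=1,\dots,N$ in turn, sweep over $(0,k]$ until
$t_k\equiv t_{k+1}\pmod E$. All these moves are allowed and synchronized. There are at most
$EN$ sweeps, and we give each one duration $1/EN$. Row $r$ has only $\la_r$ nodes, so this
phase contributes at most $EN^2=O_p(n)$ to $\Sigma$.

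Now $t_k-t_{k+1}=Eb_k$ for integers $b_k\ge0$, and by \eqref{eq:size},
\begin{equation}\label{eq:batches}
\sum_kk\,b_k=\frac1E\sum_rt_r=O_p(n).
\end{equation}
It remains to carry out $b_k$ {\bf batches} at each $k$, where a batch lowers
$t_1,\dots,t_k$ by $E$.

{\bf Divide the rows into stages:} Let $\delta=0$ in the second phase and $\delta=1$ in the
third. For $0\le u\le E$, put
\[
a_{0,u}=0,\qquad a_{j,u}=\rho^{(2j-\delta)E+u}\quad(j\ge1).
\]
Stage $j$ {\bf owns} the remaining batches at those $k$ with $a_{j,E}<k\le a_{j+1,0}$. Every
$k$ lies in such a range in at least one of the two phases.

A {\bf job} at stage $j$ consists of $E$ consecutive sweeps, indexed by $u=1,\dots,E$. There
are two kinds:
\begin{itemize}
\item an {\bf initial job}, for an owned batch at $k$, whose $u$th sweep is over $(a_{j,u},k]$;
\item a {\bf relay}, whose $u$th sweep is over $(a_{j,u},a_{j+1,u}]$.
\end{itemize}
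An initial job at stage $j$, followed by relays at stages $j-1,\dots,0$, carries out one batch.
We impose two rules. Each stage runs one job at a time. Each job at stage $j\ge1$ is followed
by its relay at stage $j-1$, which ends before the next job at stage $j$ begins.

{\bf Check the moves:} A job at stage $j$ changes only rows in $(a_{j,1},a_{j+1,E}]$, and its
synchronization involves only rows in $(a_{j,0},a_{j+1,E}]$. For an initial job, the upper limit
improves to $a_{j+1,0}$. By the rules, a relay at stage $j$ never overlaps a job at stage $j+1$.
So jobs which overlap in time involve disjoint sets of rows.

Consider the $u$th sweep of a job at stage $j$, and let $k'$ be its first row. Just before this
sweep, the current batch has lowered every row in $(a_{j,u-1},k']$ exactly $u-1$ times. By the
rules, every other batch has lowered each of these rows by $0$ or $E$. For $j\ge1$ we have
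$a_{j,u}/\rho=a_{j,u-1}$, and for $j=0$ both numbers vanish. So all moves of the sweep are
synchronized.

The first move of the sweep is allowed. For an initial job, it uses up one unit of the gap
$t_k-t_{k+1}$ belonging to its batch. For a relay, the current batch has already lowered row
$k'+1$ one more time than row $k'$. Each later move is allowed because the row below has just
been lowered.

{\bf Choose the times:} Let $o_j$ be the number of batches owned by stage $j$, and set
\[
s_j=o_j+4s_{j+1}=\sum_{i\ge j}4^{i-j}o_i .
\]
If $s_j>0$, divide the phase into $s_j$ equal periods for stage $j$. The first half of each
period is available for one job, and the second half is idle. Since $s_j\ge4s_{j+1}$, each idle
half of stage $j+1$ contains a whole period of stage $j$. Reserve that period for the relay, if
one is needed. At least $o_j$ periods remain, and we put the initial jobs in them. Both rules
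hold, and each sweep at stage $j$ has duration $1/(2Es_j)$.

{\bf Estimate $\Sigma$:} Stage $j$ touches at most $R_j=a_{j+1,E}$ rows, so it contributes at
most $2Es_jR_j$ to $\Sigma$. We have $R_{j+1}\ge8R_j$. Also, $R_j\le\rho^{3E}k$ whenever stage
$j$ owns a batch at $k$. Therefore
\[
\sum_js_jR_j=\sum_io_i\sum_{j\le i}4^{i-j}R_j\ \le\ 2\sum_io_iR_i\ \le\ 2\rho^{3E}\sum_kk\,b_k .
\]
This is $O_p(n)$ by \eqref{eq:batches}, which completes the proof.
\end{proof}

\end{document}
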